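\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}
\usepackage[utf8]{inputenc}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\td}{\tilde\delta}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Cutoff for a particle approximation of the quasi-stationary distribution of a random walk: the mixing time in a non-compact soft case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the total variation mixing time of the Fleming--Viot system of $N$ random walks on the positive integers, biased toward the origin and killed there. It is equivalent to an explicit constant times $(\log N)^2\log\log N$, and the convergence has a cutoff. No perturbative condition is needed. The upper bound comes from an exact coupling built on the null controllability of the heat equation, the control being hidden in the randomness of the rightmost particles.
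\end{abstract}

\section{Introduction}

\subsection{The problem}

Consider the continuous-time walk on $\{1,2,\dots\}$ that moves from $x$ to $x+1$ at rate $p$, moves from $x\geqslant2$ to $x-1$ at rate $q>p$, and is killed at rate $q$ when it sits at $1$. After a change of time unit,
\[p=\frac1{2\vr},\qquad q=\frac\vr2,\qquad \vr>1,\qquad\text{and we set}\quad\lambda_*=p+q-1 .\]
A quasi-stationary distribution (QSD) is a law left invariant by the evolution conditioned on survival. This walk has a one-parameter family of QSDs. From a finitely supported initial law the conditioned evolution converges, at a polynomial speed only, to the minimal one, $\nu_*(x)\propto x\vr^{-x}$ (see \cite[Section 2]{BD26}).

The usual approximation of a QSD is the Fleming--Viot system, in which $N$ copies of the process run in parallel and a killed copy restarts from the position of a randomly chosen one. How long must it be run before it is stationary? For a diffusion on the torus whose killing rate has small variations, Journel and Monmarch\'e \cite{JM} prove convergence at a rate independent of $N$, so that a time of order $\log N$ is enough. They ask how the convergence of the particle system is related to that of the conditioned process away from this perturbative regime.

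The biased walk is the basic example in which the conditioned process has no spectral gap, so that the relaxation time must come from the finiteness of $N$. It is also a model of a pulled front with microscopic noise, in the sense of Brunet and Derrida \cite{BD97,BD26}. We find its mixing time, with the exact constant, and prove that the distance to equilibrium falls abruptly from $1$ to $0$.

The result is stated in Section~\ref{sec:main} and compared with the literature in Section~\ref{sec:related}. Section~\ref{sec:proofs} is devoted to the proof. After some tools (Section~\ref{sec:tools}), we bound the invariant measure (Section~\ref{sec:inv}) and describe the relaxation of one system (Section~\ref{sec:profile}). We then bring two systems close to each other (Section~\ref{sec:coupling}), make them equal (Section~\ref{sec:exact}), and conclude (Section~\ref{sec:concl}).

\subsection*{Notations and conventions}

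Vectors are indexed by $x\geqslant1$ and take the value $0$ at $x=0$. We write $\la u,v\ra=\sum u_xv_x$ and $\|v\|_1=\sum|v_x|$, and $\ind_y$ is the indicator of the site $y$. Throughout,
\[L=\log_\vr N,\qquad \beta_x=\vr^x/N,\]
and $N$ is large. The constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O$, may depend on $\vr$ and on parameters that have been fixed, but never on $N$, on time or on the initial configuration. The letter $\Lambda$ stands for a quantity $C(\log L)^C$ that may change from line to line.

\subsection{The algorithm and main result}\label{sec:main}

The state is the vector $n=(n_x)_{x\geqslant1}$ of occupation numbers, with $\sum n_x=N$. A killed particle takes the position of a particle drawn uniformly among all $N$. As in \cite{JM}, it may draw itself; the other convention is covered at the end of Section~\ref{sec:concl}. The chain thus has three kinds of transitions, which we call \emph{channels}:
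\begin{itemize}
\item a step from $x$ to $x+1$, at rate $pn_x$;
\item a step from $x\geqslant2$ to $x-1$, at rate $qn_x$;
\item a rebirth, which moves a particle from $1$ to $x\geqslant2$, at rate $an_x$, where $a=qn_1/N$.
\end{itemize}
Let $P_t$ be its semigroup. The state space is infinite, so the initial conditions have to be restricted. For $K>0$ put
\[V(n)=\frac1N\sum_x x\vr^xn_x,\qquad \mathcal C_K=\{n:\ V(n)\leqslant L^K\}.\]
For large $N$, this class contains all configurations supported in a given finite set.

\begin{thm}\label{thm:main}
Let $\vr>1$. For large $N$ the chain has a unique invariant law $\pi_N$, and $\lim_{K\to\infty}\limsup_{N\to\infty}\pi_N(\mathcal C_K^c)=0$. Set
\[t_N=\frac{2}{3\pi^2}\,L^2\log L,\qquad \Delta_N(t)=\sup_{n\in\mathcal C_K}\|P_t(n,\cdot)-\pi_N\|_{TV}.\]
Then, for all $K>0$ and $\eta\in(0,1)$,
\[\Delta_N\big((1-\eta)t_N\big)\underset{N\to\infty}\longrightarrow1,\qquad \Delta_N\big((1+\eta)t_N\big)\underset{N\to\infty}\longrightarrow0 .\]
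The first limit is already obtained when all the particles start at $1$.
\end{thm}

For arbitrary rates $p<q$, the mixing time is therefore equivalent to
\[\frac{4\,(\log N)^2\log\log N}{3\pi^2\sqrt{pq}\,\log^2(q/p)} .\]
In particular no bound of the form $N^Ce^{-\kappa t}$ with $\kappa$ independent of $N$ holds here, although the killing rate is bounded.

The value of $t_N$ can be guessed as follows. Once multiplied by $\vr^x$, the density of particles solves, up to normalization, the heat equation on an interval of length about $L$. Its shape relaxes at the rate $3\pi^2/(2L^2)$, the gap between the first two eigenvalues. The rightmost particles perturb this shape by a relative amount of about $1/L$, and $t_N$ is the time at which the memory of the initial condition falls to that level.

This argument gives the lower bound, but it does not explain the upper bound. The bulk of the system follows the heat equation with a precision that is a negative power of $N$, and dissipation alone would need a time of order $L^3$ to erase the initial condition at this precision. The noise at the right end is large enough to hide the initial condition, but it enters the equation only as a boundary condition. It suffices because the heat equation can be steered exactly to zero from its boundary.

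We do not determine the width of the cutoff window, and we do not treat the Brownian version of the model.

\subsection{Related works}\label{sec:related}

The particle approximation of QSDs goes back to \cite{BHM,DM}. Convergence of the $N$-particle system at a rate independent of $N$ is proved under perturbative conditions in \cite{CT,JM}, and for hard killing at low temperature in \cite{JM2}. Errors on the empirical measure that are uniform in time are obtained in \cite{JR,CCJS}. These works concern processes whose conditioned evolution is strongly stable.

For the biased walk, Asselah and Thai \cite{AT} prove ergodicity at fixed $N$. For its Brownian analogue, Tough \cite{T} proves that the stationary empirical measure converges to the minimal QSD; see \cite{AFGJ,CV} for other models with several QSDs. Brunet and Derrida \cite{BD26} solve the hydrodynamic equation and predict the finite-size correction to the killing rate. For related models of selection, the effect of $N$ on the speed, the fluctuations and the genealogy is predicted in \cite{BD97,BDMM} and studied rigorously in \cite{BG,BBS,M}. The relaxation scale $\log^2N$ appears in these works, and the genealogical scale is $\log^3N$, which is much longer than $t_N$. We know of no earlier determination of the total variation mixing time for a model of this class.

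Several ingredients of the proof are borrowed. The martingales that linearize the system are classical \cite{DM,V}, and the use of sine weights on an interval of length about $L$ comes from \cite{BD97,BBS,M}. Our starting coupling is in the spirit of \cite{CT,JM}. Null controllability of the heat equation is due to Fattorini and Russell \cite{FR}, and Lemma~\ref{lem:null} is a lattice version of the construction of \cite{MRR}. Combining a control with Girsanov's theorem is a standard idea in the ergodic theory of stochastic PDEs \cite{H,S}. The difficulty here is that the control must first act at sites that are empty most of the time, through single particles whose progeny has heavy tails.

\section{Proofs}\label{sec:proofs}

\subsection{The linear structure}\label{sec:tools}

Set $z_x=\beta_xn_x$ and $h_x=\vr^{-x}$ for $x\geqslant1$, and $Dv_x=\frac12(v_{x+1}+v_{x-1})-v_x$. From the rates,
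\begin{gather}
\la z,h\ra=1,\qquad a=z_1/2,\qquad a-\lambda_*=-\la z,Dh\ra,\label{eq:alg}\\
\dd z=\big(Dz+(a-\lambda_*)z\big)\dd t+\dd M,\label{eq:sde}
\end{gather}
where $M$ is a martingale. For a test function $g$, the predictable bracket of $\la M,g\ra$ grows at a rate at most
\begin{equation}\label{eq:qv}
C\sum_x\beta_xz_x\max_{|y-x|\leqslant1}g_y^2 .
\end{equation}
Let $G_{r,t}=\exp\int_r^t(a_s-\lambda_*)\dd s$ and $G_t=G_{0,t}$. Then $z/G$ solves the heat equation up to a martingale. Since $V=\sum xz_x$, the process $V/G$ is a nonnegative local martingale. Note also that $V\geqslant1$ and that $\log G$ is $q$-Lipschitz.

Let $H^R_t$ be the semigroup of $D$ on $\{1,\dots,R-1\}$ with zero boundary values, and $d_R(x)=\min(x,R-x)_+$. With $\omega_k=1-\cos(k\pi/R)$,
\begin{gather}
H^R_t(x,y)=\frac2R\sum_{k=1}^{R-1}e^{-\omega_kt}\sin\frac{k\pi x}R\sin\frac{k\pi y}R,\label{eq:sine}\\
\int_0^\infty H^R_t(x,y)\dd t=\frac2R(x\wedge y)(R-x\vee y)\leqslant2\min\Big(d_R(x),\,d_R(y),\,\frac{x(R-y)}R\Big).\label{eq:green}
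\end{gather}

\begin{lem}\label{lem:heat}
Let $L/3\leqslant R\leqslant3L$ and $i\in\{0,1\}$.
\begin{enumerate}
\item For $t\geqslant L^2/4$, $|\partial_t^iH^R_t(x,y)|\lesssim L^{-3-2i}e^{-\omega_1t}d_R(x)d_R(y)$. If the term $k=1$ is removed from \eqref{eq:sine}, the same holds with $\omega_2$ in place of $\omega_1$.
\item For all $t\geqslant0$, $|\partial_t^i(H^R_th)_{R-1}|\leqslant\Lambda L^{-3-2i}e^{-\omega_1t}$.
\item For all $t\geqslant0$, $H^R_t(1,1)\gtrsim L^{-3}e^{-\omega_1t}$. There is a constant $C_0$ such that $H^R_{C_0L^2}(y,1)\gtrsim L^{-3}$ for $1\leqslant y<R$.
\end{enumerate}
\end{lem}
\begin{proof}
Use in \eqref{eq:sine} that $|\sin k\vartheta|\leqslant k\sin\vartheta$ on $[0,\pi]$, that $\omega_k\asymp k^2/L^2$, and that $\omega_k-\omega_l\gtrsim k^2/L^2$ for $k>l$, $l\in\{1,2\}$. This gives the first point, and the second one for $t\geqslant L^2/\log^2L$. For smaller $t$, the walk started at $R-1$ reaches $R/2$ with probability at most $e^{-c\log^2L}$, and $|D^ih_x|\lesssim\vr^{-x}$. For the last point, all the terms of \eqref{eq:sine} are nonnegative when $x=y$, and the first term dominates at time $C_0L^2$ if $C_0$ is large.
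\end{proof}

Note that $\la H^R_tv,Dh\ra=\partial_t\la H^R_tv,h\ra+O(\vr^{-R}\|v\|_1)$. In Sections~\ref{sec:profile} and~\ref{sec:coupling} all relevant quantities are bounded below by powers of $L$, and we drop without comment errors that are $O(N^{-1/2})$. Examples are the last error, and the contribution of the sites $x\geqslant L-C\log L$ to $\la z,h\ra$ when $V\leqslant L^C$.

\begin{lem}\label{lem:null}
Let $L/3\leqslant R\leqslant3L$ and let $v^0$ be a vector on $\{1,\dots,R-1\}$. There is a smooth family $(v_x(t))_{1\leqslant x\leqslant R}$, linear in $v^0$, such that $\partial_tv=Dv$ and $v(0)=v^0$ on $\{1,\dots,R-1\}$, and $v(t)=0$ for $t\geqslant L^2$. Moreover $|v_x(t)|\lesssim\|v^0\|_1$ and $|v_R(t)|\lesssim\|v^0\|_1/L$.
\end{lem}
\begin{proof}
The equation reads $v_{x+1}=2v_x-v_{x-1}+2\partial_tv_x$. For any smooth $y$, its solution with $v_0=0$ and $v_1=y$ is
\[v_x=\sum_{k=0}^{x-1}\binom{x+k}{2k+1}2^ky^{(k)} .\]
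Take $y(t)=\chi(t/L^2)(H^R_tv^0)_1$, where $\chi$ is a Gevrey function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, with $|\chi^{(k)}|\leqslant C^{k+1}k!^{3/2}$. For $t\leqslant L^2/2$ we get $v(t)=H^R_tv^0$ and $v_R=0$. For $t\geqslant L^2/2$, formula \eqref{eq:sine} and $\omega^ke^{-\omega t/2}\leqslant k!(2/t)^k$ give $|\partial_t^k(H^R_tv^0)_1|\leqslant C^{k+1}k!L^{-2k-2}\|v^0\|_1$. By the Leibniz rule, $|y^{(k)}|\leqslant C^{k+1}k!^{3/2}L^{-2k-2}\|v^0\|_1$. The binomial coefficient is at most $(2R)^{2k+1}/k!^2$, so $|v_x|\lesssim L^{-1}\|v^0\|_1\sum_kC^k/\sqrt{k!}$.
\end{proof}

\begin{lem}\label{lem:gir}
Suppose that, in some filtration, a configuration $n'$ jumps in each channel with a predictable intensity $\tilde r\in[r'/2,2r']$, where $r'$ is the rate prescribed in Section~\ref{sec:main} for the current value of $n'$. Define the \emph{cost} as $\E\int_0^T\sum_{\rm channels}(\tilde r-r')^2/r'\,\dd t$. On $[0,T]$, the total variation distance between the law of the path of $n'$ and that of the Fleming--Viot system is at most the square root of the cost.
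\end{lem}
\begin{proof}
By Girsanov's theorem for point processes, $n'$ has the prescribed rates under a measure $\mathbb Q$ such that the relative entropy of $\P$ with respect to $\mathbb Q$ is $\E\int\sum(\tilde r\log(\tilde r/r')-\tilde r+r')\dd t$. This is at most the cost. Apply Pinsker's inequality.
\end{proof}

\subsection{The invariant measure}\label{sec:inv}

We first show that $G$ cannot be large, since the population would otherwise exceed $N$.

\begin{lem}\label{lem:growth}
Let $1\leqslant y<R$, $T>0$, $g\in(0,1]$ and $\kappa=H^R_T(y,1)$. If at least $k$ particles start in $[y,\infty)$, then
\[\P\Big(\inf_{t\leqslant T}G_t\geqslant g,\ G_T>\frac{2N}{\kappa k\vr^{y-1}}\Big)\lesssim\frac{T\vr^{R-y}}{gk\kappa^2}.\]
\end{lem}
\begin{proof}
Mark $k$ such particles, the one at $x$ with the integer $o=x-y\geqslant0$. A particle loses its mark when it leaves $(o,o+R)$, and a reborn particle receives the mark, if any, of the particle it copies. Summing over the marked particles, with positions $X$, put
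\[F_t=G_t^{-1}\sum\vr^{X-o}H^R_{T-t}(X-o,1),\qquad \bar F_t=G_t^{-1}\sum\vr^{X-o}.\]
The computation behind \eqref{eq:sde} shows that $F$ is a martingale and $\bar F$ a supermartingale, with $F_0=\kappa k\vr^y$ and $\bar F_0=k\vr^y$. The bracket of $F$ grows at a rate at most $C\vr^R\bar F_t/G_t$. Stopped when $G$ goes below $g$, $F$ thus has variance at most $CT\vr^{R+y}k/g$. On the event in the statement, $F_T\leqslant\vr N/G_T<F_0/2$. Apply Chebyshev's inequality.
\end{proof}

\begin{lem}\label{lem:clock}
There is $C_1$ such that, from any configuration, with probability at least $1-N^{-1/3}$ we have $G_{s,t}\leqslant L^{C_1}$ for all $0\leqslant s\leqslant t\leqslant L^2\log L$.
\end{lem}
\begin{proof}
For integers $s<t\leqslant L^2\log L$, apply Lemma~\ref{lem:growth} on $[s,t]$ with $y=1$, $k=N$, $R=\lfloor L/2\rfloor$ and $g=e^{-q}$. By Lemma~\ref{lem:heat}, $\kappa\geqslant L^{-C}$. Outside an event of probability $L^{C'}N^{-1/2}$, there is therefore no such pair with $\inf_{r\in[s,t]}G_{s,r}\geqslant e^{-q}$ and $G_{s,t}>2L^C$. If $G_{s,t}>2L^C$ for some integers $s<t$, replacing $s$ by an integer that minimizes $G$ on $[s,t]$ produces such a pair. Real times follow because $\log G$ is Lipschitz.
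\end{proof}

\begin{prop}\label{prop:inv}
For every $B>2(C_1+1)$ there is $K$ such that, for large $N$, the chain is positive recurrent and $\pi_N(\mathcal C_K^c)\leqslant2(C_1+1)/B$.
\end{prop}
\begin{proof}
Let $T=(C_0+1)L^2$. We claim that, for a suitable $K$,
\begin{equation}\label{eq:drop}
\P\big(\inf_{t\leqslant T}G_t\leqslant L^{-B}\big)\to1\quad\text{uniformly over initial configurations outside }\mathcal C_K .
\end{equation}
Put $i=B+C_1+9$. Call a configuration \emph{seeded} if, for some $y\leqslant2L$, there are $k\geqslant L^i$ particles in $[y,\infty)$ with $k\beta_y\geqslant L^i$. From a seeded configuration, apply Lemma~\ref{lem:growth} with $R=\max(y+1,\lfloor L/2\rfloor)$, time $C_0L^2$ and $g=L^{-B-C_1}$. As $\kappa\gtrsim L^{-3}$, the threshold in that lemma is $O(L^{3-i})$, hence below $g$. Also $\vr^{R-y}/k\lesssim L^{-i}$. So $G$ stays above $g$ with probability $O(L^{8-i}/g)=O(1/L)$. In view of Lemma~\ref{lem:clock}, it remains to see that, with probability tending to one, the configuration is seeded at time $0$ or at some deterministic time $t_1\leqslant L^2$, unless $G$ has already gone below $L^{-B}$.

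Let $V>L^K$ with $K\geqslant i+3$. Either some particle is in $[2L,\infty)$, or $\beta_yn_y\geqslant L^{K-3}$ for some $y<2L$. If the configuration is not seeded, it follows that some particle is at a site $x_0\geqslant L+(K-3-i)\log_\vr L$. Its descendants are itself and the particles that copy one of its descendants. Let $k_t$ be their number, $A_t=\int_0^ta_s\dd s$ and $t_1=(2i+2+B)\log L/\lambda_*$.

Until a descendant reaches $\lceil L\rceil$, two processes are supermartingales. The first is $e^{-3qt}\sum e^{x_0-X}$, summed over the descendants. The second is $e^{A_t/2}/k_t$, because $k_t$ increases by one at rate $ak_t$. By the first one, if $K$ is large, no descendant reaches $\lceil L\rceil$ before $t_1$, except with probability $1/L$. If $G_{t_1}>L^{-B}$ then $A_{t_1}\geqslant(2i+2)\log L$, and the second one gives $k_{t_1}\geqslant L^i$, except with probability $1/L$. The configuration is then seeded with $y=\lceil L\rceil$. This proves \eqref{eq:drop}.

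By Jensen's inequality, $\E\log(V_T/V_0)\leqslant\E\log G_T$. Lemma~\ref{lem:clock}, \eqref{eq:drop} and $\log G_T\leqslant qT$ then give
\[P_T\log V-\log V\leqslant\big(C_1+1-\tfrac B2\ind_{\mathcal C_K^c}\big)\log L .\]
The chain is irreducible, $\mathcal C_K$ is finite and $\log V\geqslant0$. Foster's criterion gives positive recurrence, and the right-hand side has a nonnegative integral under $\pi_N$ \cite[Theorems 11.3.4 and 14.3.7]{MT}.
\end{proof}

\subsection{Relaxation of the profile}\label{sec:profile}

Fix $K$, and set $C_2=C_1+K+3$, $C_3=3C_2+6$ and $\ell=\lceil L+C_2\log_\vr L\rceil+2$. Given $j\geqslant2C_3+40$, let $b$ be an integer with $\beta_b\asymp L^{-j}$. The level $\ell$ will lie above all the particles, and below $b$ the noise will be negligible. From now on $H=H^b$, and the $\omega_k$ are those of $R=b$. Let $\varphi$ be the multiple of $\sin(\pi x/b)\ind_{x<b}$ such that $\la\varphi,h\ra=1$, so that $\varphi\asymp d_b$. Finally put
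\[\theta_t=e^{-(\omega_2-\omega_1)t}+\Lambda/L .\]
Since $\omega_2-\omega_1=\frac{3\pi^2}{2L^2}(1+O(\frac{\log L}L))$, we have $\theta_t\leqslant\Lambda/L$ for $t\geqslant t_N$.

\begin{prop}\label{prop:base}
For each initial configuration in $\mathcal C_K$ there is a stopping time $\tau^b\leqslant L^2\log L$ of the path, with $\P(\tau^b<L^2\log L)\to0$ uniformly, such that the following holds.
\begin{enumerate}
\item For $r\leqslant t<\tau^b$, $V_t\leqslant L^{C_2}$, so that $n_x(t)=0$ for $x\geqslant\ell-1$. On $\{1,\dots,b-1\}$, the vector $\gamma(s)=z(s)/G_{r,s}$ satisfies
\begin{equation}\label{eq:duh}
\gamma(t)=H_{t-r}\gamma(r)+\frac12\int_r^tH_{t-s}(b-1,\cdot)\gamma_b(s)\dd s+O(L^{C_3-j/2}).
\end{equation}
\item For $t_N/2\leqslant t<\tau^b$,
\[a_t=\lambda_*+\omega_1+O(\theta_t/L^2),\qquad z(t)\geqslant\varphi/2,\qquad\int_{t_N/2}^tz_b(s)\dd s\leqslant\Lambda L^2 .\]
\item For $t\geqslant t_N/2$,
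\[\E[z_x(t);\,t\leqslant\tau^b]\lesssim d_\ell(x),\qquad\E[\|z(t)-\varphi\|_1;\,t\leqslant\tau^b]\lesssim\theta_tL^2 .\]
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Crude bounds.} Let $\mathcal M(t)=\int_0^tG_s^{-1}\dd M_s$, which is a function of the path by \eqref{eq:sde}. Let $\tau_0$ be the first time at which $V>L^{C_2}$, or $|\log G|>C_2\log L$, or $|\mathcal M_x|>L^{2C_2+3}\sqrt{\beta_x}$ for some $x<\ell$. With probability tending to one, on $[0,L^2\log L]$ we have $G\leqslant L^{C_1}$ by Lemma~\ref{lem:clock}, and $V/G\leqslant L^{K+1}$ by the maximal inequality. As $V\geqslant1$, the first two conditions are then not met. Before $\tau_0$, \eqref{eq:qv} bounds the rate of the bracket of $\mathcal M_x$ by $CL^{3C_2}\beta_x$, so Doob's inequality rules out the third. Hence $\P(\tau_0\leqslant L^2\log L)\to0$.

The error in \eqref{eq:duh} is $G_r\int_r^tH_{t-s}\dd\mathcal M(s)$. Integrating by parts, it is at most $G_r(2+2t)\sup_{x<b,s\leqslant t}|\mathcal M_x(s)|$. This proves the first point for $t<\tau_0\wedge L^2\log L$.

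\emph{A time at which the weight is not concentrated at the right end.} Let $S=\sum z_xx(\ell-x)/\ell$, which is comparable to $\la z,d_\ell\ra$. Up to time $\tau_0$, $S\geqslant1/2$, and the drift of $S$ is $(a-\lambda_*)S-\|z\|_1/\ell$. By concavity, $\log(S/G)+\int\|z\|_1/(\ell S)\,\dd t$ is a supermartingale. As $\|z\|_1\geqslant V/\ell$,
\[\E\int_0^{\tau_0\wedge L^2}\frac{V_t}{\ell^2S_t}\dd t\lesssim\log L .\]
So the first time $\sigma$ at which $V\leqslant S\log^2L$ is at most $L^2$, with probability tending to one. In the rest of the proof $S$ is the value at time $\sigma$, and $\gamma(t)=z(t)/G_{\sigma,t}$. Since $d_b(x)\geqslant d_\ell(x)-3(\ell-b)x/\ell$ and $\ell-b\lesssim\log L$, we have $\la z(\sigma),\varphi\ra\asymp S$.

\emph{The boundary term.} No particle reaches $\ell$ before $\tau_0$, so $\E[\gamma(t);t\leqslant\tau_0\,|\,\mathcal F_\sigma]\leqslant H^\ell_{t-\sigma}z(\sigma)$. The first eigenvalues for $R=b$ and $R=\ell$ differ by $O(L^{-3}\log L)$. By Lemma~\ref{lem:heat}, for $\sigma+L^2/4\leqslant t\leqslant L^2\log L$,
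\begin{equation}\label{eq:first}
\E[\gamma_x(t);\,t\leqslant\tau_0\,|\,\mathcal F_\sigma]\lesssim SL^{-3}e^{-\omega_1(t-\sigma)}d_\ell(x).
\end{equation}
Let $I_t=\int_\sigma^te^{\omega_1(s-\sigma)}\gamma_b(s)\dd s$. We use the last bound of \eqref{eq:green} on $[\sigma,\sigma+L^2/4]$, and \eqref{eq:first} afterwards. The conditional mean of $I$ at time $\tau_0\wedge L^2\log L$ is then $O(SL^{-1}\log^3L)$. Define $\tau^b$ as the minimum of $\tau_0$, of $L^2\log L$, of the time at which $I$ reaches $SL^{-1}\log^4L$, and of $L^2$ if $\sigma>L^2$.

\emph{Conclusion.} Let $t_N/2\leqslant t<\tau^b$. Apply \eqref{eq:duh} with $r=\sigma$. The first mode of $H_{t-\sigma}z(\sigma)$ is $\alpha_t\varphi$, with
\[\alpha_t\asymp SL^{-3}e^{-\omega_1(t-\sigma)}\gtrsim L^{-9}.\]
By Lemma~\ref{lem:heat}, the other modes are $O(\alpha_t\theta_td_b)$, and so is the error of \eqref{eq:duh}. The boundary integral $\mathcal B$ is nonnegative. By the second point of Lemma~\ref{lem:heat} and the bound on $I$,
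\[\la\mathcal B,h\ra+L^2|\la\mathcal B,Dh\ra|\leqslant\alpha_t\Lambda/L .\]
Testing \eqref{eq:duh} against $h$ and $-Dh$ and using \eqref{eq:alg}, we obtain
\begin{equation}\label{eq:G}
1/G_{\sigma,t}=\alpha_t\big(1+O(\theta_t)\big),\qquad (a_t-\lambda_*)/G_{\sigma,t}=\alpha_t\big(\omega_1+O(\theta_t/L^2)\big).
\end{equation}
The second point follows, using $\mathcal B\geqslant0$ and the bound on $I$. The first bound of the third point follows from \eqref{eq:first} and \eqref{eq:G}.

For the last bound, the sites $x\geqslant b$ contribute at most $\Lambda$ in mean, so it remains to estimate $G_{\sigma,t}\|\mathcal B\|_1$. The times $s\leqslant t-L^2$ contribute at most $\Lambda L$, by Lemma~\ref{lem:heat} and the bound on $I$. The later times contribute at most $\Lambda L$ in mean, because $\E[z_b(s);s\leqslant\tau^b]\leqslant\Lambda$ and $\int_0^\infty\|H_u(b-1,\cdot)\|_1\dd u\leqslant b$. Here the bound on $z_b(s)$ is used from time $t_N/2-L^2$ on, where the same proof applies.
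\end{proof}

By the second point, $G_{s,t}=e^{\omega_1(t-s)}(1+o(1))$ when $t_N\leqslant s\leqslant t<\tau^b$ and $t-s\lesssim L^2$. The next lemma concerns sites that may be empty most of the time, and shows that they are still visited enough.

\begin{lem}\label{lem:occ}
Let $\eta\in(0,1)$, let $y>b$ satisfy $\beta_y\leqslant L^{2-\eta}$, and let $J\subset[t_N,L^2\log L)$ be an interval of length $L^2/\lceil\log L\rceil$. Then
\[\P\Big(\int_Jz_y\dd t<c|J|,\ \sup J<\tau^b\Big)\leqslant\Lambda L^{-\eta}.\]
\end{lem}
\begin{proof}
Let $W=\lfloor\log^2L\rfloor$, and let $g_x=(1-(y-x)/W)_+^2$ for $x\leqslant y$ and $g_x=0$ for $x>y$. Then $Dg\geqslant0$ except that $Dg_y\geqslant-1$, and $Dg_x=W^{-2}$ for $y-W<x<y$. With $\gamma(t)=z(t)/G_{\inf J,t}\asymp z(t)$, equation \eqref{eq:sde} gives
\[\int_J\gamma_y\dd t\geqslant W^{-2}\int_J\sum_{y-W<x<y}\gamma_x\,\dd t-\la\gamma(\sup J),g\ra+\text{martingale}.\]
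The first term is at least $c|J|$, since $z\geqslant\varphi/2$ and $y-b\lesssim\log L$. By Proposition~\ref{prop:base} and \eqref{eq:qv}, with everything stopped at $\tau^b$, the second term has mean at most $\Lambda$ and the martingale has variance at most $\Lambda\beta_y|J|$. Markov's and Chebyshev's inequalities conclude.
\end{proof}

\subsection{The basic coupling and its control}\label{sec:coupling}

Fix a small $\eta>0$, and an exponent $j_1$ that will be given by Proposition~\ref{prop:exact}. Choose $j$ so large that the error in \eqref{eq:duh} is $O(L^{-j_1-20})$. Let $n$ and $n'$ start from two configurations of $\mathcal C_K$. Primes denote the quantities attached to $n'$, and $\delta=z'-z$. In each channel, the two systems jump together at the smaller of their two rates, and the one with the larger rate also jumps alone at the difference. The system $n$ always has its true rates. Those of $n'$ will sometimes be modified.

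From time $t_N$ on, we divide time into \emph{stages} $[s_k,s_{k+1}]$, with $s_k=t_N+kT$ and $T=T_0L^2$. The constant $T_0\geqslant3$ will depend only on $\vr$. Let $\ve_0=L^{-1+\eta}$.
\begin{itemize}
\item If $\ve_k>L^{-1-4\eta}$, stage $k$ is \emph{free} and $\ve_{k+1}=\ve_k/2$.
\item Otherwise, stage $k$ is \emph{steered} and $\ve_{k+1}=\ve_k(\log L)^{-1/4}$.
\end{itemize}
We stop at the first index $k_*$ such that $\ve_{k_*}\leqslant L^{-j_1-3}$. There are $O(\log L/\log\log L)$ steered stages, so
\begin{equation}\label{eq:time}
s_{k_*}\leqslant t_N+(8\eta T_0+o(1))L^2\log L .
\end{equation}
We take $8\eta T_0<1/2$, so that $s_{k_*}+2L^2<L^2\log L$.

When working in a given stage, we put the origin of time at its beginning, normalize $G$ and $G'$ there, and write $\ve=\ve_k$. Let $\td=z'/G'-z/G$. Since $\la z,h\ra=\la z',h\ra=1$,
\begin{equation}\label{eq:id}
\delta=G'\td+(G'/G-1)z,\qquad G'/G-1=-G'\la\td,h\ra .
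\end{equation}
Also, $\td$ satisfies \eqref{eq:duh} as long as both systems satisfy the conclusions of Proposition~\ref{prop:base}. Thus $\td$ is determined by its initial value and its boundary value $\td_b$. The purpose of the steering is to make $\td_b$ imitate a null control.

\medskip\noindent\textbf{The steering.} In a steered stage, choose integers $b<b_0<b_1<b_2<\ell$ with
\[\beta_{b_0}\asymp\ve L^{3-\eta},\qquad\beta_{b_1}\asymp\ve L^3,\qquad\beta_{b_2}\asymp\ve L^3\log L .\]
We act at $b_0$, we will measure the effect with a test function that vanishes at $b_1$, and we give up if the two systems differ at or above $b_2$. It is important that $b_2-b_1\asymp\log\log L$ is much smaller than $b_1-b_0\asymp\log L$. The test function is $g_x=\int_0^\infty H^{b_1}_t(b,x)\dd t$, extended by zero. By \eqref{eq:green},
\[Dg=-\ind_b+\tfrac b{b_1}\ind_{b_1},\qquad g_x\leqslant2(b_1-x)_+,\qquad\max g\lesssim\log L,\qquad g_{b_0}\asymp\log L .\]

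Let $v$ be given by Lemma~\ref{lem:null} for $R=b$ and $v^0=\delta(0)\ind_{x<b}$. Divide $[0,L^2]$ into $\lceil\log L\rceil$ equal intervals $J$, and give each the quota $Q_J=g_{b_0}^{-1}\int_Jv_b\dd t$. Multiply the rate of rebirth into $b_0$ of the system $n'$ by $1+u(t)$, and set
\[U(t)=\int_0^tu\,a'z'_{b_0}/G'\,\dd s .\]
On $J$, we take $u=\mathrm{sign}(Q_J)\,\ve L^{1+\eta}$ until the increment of $U$ over $J$ reaches $Q_J$, and $u=0$ afterwards. After time $L^2$, $u=0$. Note that $|u|\leqslant L^{-3\eta}$.

\medskip\noindent\textbf{The stopping time.} Let $\tau$ be the first time at which the time $\tau^b$ of either system is reached, or at which one of the following occurs in some stage $k\leqslant k_*$:
\begin{enumerate}
\item[(a)] at the beginning of the stage, $\|\delta\|_1>\ve_kL^{2+\eta}$;
\item[(b)] the integral of $|\delta_b|$ since the beginning of the stage reaches $\ve_kL^{3+\eta}$;
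\item[(c)] the stage is steered and $\delta_x\neq0$ for some $x\geqslant b_2$;
\item[(d)] the stage is steered and an interval $J$ ends with its quota unmet.
\end{enumerate}
After $\tau$ the true rates are used. We write $\E_t$ for the expectation restricted to $\{\tau\geqslant t\}$. By Lemma~\ref{lem:null}, before $\tau$,
\begin{equation}\label{eq:U}
\int_0^t|\dd U|+\Big|g_{b_0}U(t)-\int_0^tv_b\dd s\Big|\lesssim\frac{L\|\delta(0)\|_1}{\log L}.
\end{equation}

\begin{lem}\label{lem:mismatch}
In stage $k$ and before $\tau$, $|a'-a|\leqslant\ve_kL^{2\eta-2}$. Consequently $|G'/G-1|\lesssim\ve_kL^{2\eta}$.
\end{lem}
\begin{proof}
For $k=0$, Proposition~\ref{prop:base} gives $|a'-a|\leqslant\Lambda L^{-3}$. Let $t<\tau$ belong to stage $k\geqslant1$, and assume the bound at all earlier times. In this proof only, normalize $G$ and $G'$ at $r=s_{k-1}$. By (b), Proposition~\ref{prop:base} and $\ve_{k-1}\leqslant\Lambda\ve_k$,
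\[\int_r^t|\td_b|\dd s\lesssim\ve_{k-1}L^{3+\eta}+\ve_{k-1}L^{2\eta}\Lambda L^2\leqslant\Lambda\ve_kL^{3+\eta}.\]
Since $t-r\geqslant L^2$, formula \eqref{eq:duh}, Lemma~\ref{lem:heat} and (a) give
\[|\la\td(t),h\ra|+L^2|\la\td(t),Dh\ra|\leqslant\Lambda\ve_kL^\eta .\]
By \eqref{eq:alg} and \eqref{eq:id}, $a'-a=-G'\big(\la\td,Dh\ra+(a-\lambda_*)\la\td,h\ra\big)$, and $|a-\lambda_*|\lesssim L^{-2}$. Hence $|a'-a|\leqslant\Lambda\ve_kL^{\eta-2}$ at time $t$. There is thus no first time at which the bound fails.
\end{proof}

We will prove by induction on $k$ that
\begin{equation}\label{eq:H}
\E\big[\|\delta(s_k)\|_1;\ \tau\geqslant s_k\big]\leqslant\ve_kL^2 .
\end{equation}
For $k=0$ this follows from the last point of Proposition~\ref{prop:base}. The next estimates ignore all cancellations.

\begin{lem}\label{lem:mom}
Assume \eqref{eq:H} at the beginning of a stage, and let $w_x(t)=\E_t(|\delta_x(t)|+|\td_x(t)|)$. Then
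\begin{equation}\label{eq:w}
w_x(t)\lesssim\ve L^{2\eta}d_\ell(x)\quad\text{for }2L^2\leqslant t\leqslant T,\qquad\int_0^T\|w\|_1\dd t\lesssim\ve L^{4+2\eta}.
\end{equation}
In a free stage, $\int_0^Tw_b\dd t\leqslant\Lambda\ve L^{2+2\eta}$. In a steered stage, for $x<b_2$,
\begin{equation}\label{eq:w2}
\int_0^Tw_x\dd t\lesssim(b_2-x)\frac{\ve L^3}{\log L}.
\end{equation}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:mismatch} and Proposition~\ref{prop:base}, $\E_t|G'/G-1|z_x\lesssim\ve L^{2\eta}d_\ell(x)$, and this satisfies all the stated bounds. So does $|\delta_1|=2|a'-a|$. By \eqref{eq:id}, it is therefore enough to consider $\bar w_x(t)=\E_t|\delta_x(t)|/G'_t$ for $x\geqslant2$. Set $\bar w_1=0$.

A step made by one system alone lowers $|n'-n|$ by one at its source, and raises it by at most one at its target. Rebirths into $x$ made by one system alone occur at a rate at most $a'|n'_x-n_x|+|a'-a|n_x+|u|a'n'_x\ind_{x=b_0}$. Stopping at $\tau$ can only lower $\bar w$. Therefore, in integrated form,
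\[\partial_t\bar w\leqslant D\bar w+C\ve L^{2\eta-2}d_\ell+\mu(t)\ind_{b_0},\]
where the second term also accounts for the effect of $\delta_1$ on site $2$. Here $\mu=\E_t|\dot U|$ vanishes in a free stage. In a steered stage it is supported in $[0,L^2]$, and $\int\mu\lesssim\ve L^3/\log L$ by \eqref{eq:U} and \eqref{eq:H}.

As $\bar w_\ell=0$ and $H^\ell_td_\ell\leqslant d_\ell$, the comparison principle gives
\[\bar w(t)\leqslant H^\ell_t\bar w(0)+C\ve L^{2\eta}d_\ell+\int_0^tH^\ell_{t-s}(b_0,\cdot)\mu(s)\dd s .\]
We have $\|\bar w(0)\|_1\leqslant\ve L^2$, and $d_\ell(b)$ and $d_\ell(b_0)$ are $O(\log L)$. Lemma~\ref{lem:heat} and \eqref{eq:green} now yield \eqref{eq:w} and the bound for a free stage. In a steered stage $\bar w_{b_2}=0$ by (c), so we may compare with $H^{b_2}$ instead. Its Green function at $x$ is at most $2(b_2-x)$. The initial condition and the sources have total mass $O(\ve L^{2+2\eta}+\ve L^3/\log L)$, and \eqref{eq:w2} follows.
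\end{proof}

\begin{lem}\label{lem:contr}
If $T_0$ is large enough, depending only on $\vr$, then \eqref{eq:H} holds for all $k\leqslant k_*$.
\end{lem}
\begin{proof}
Assume \eqref{eq:H} at the beginning of a stage. Write $\td(T)=\alpha\varphi+r$, where $\alpha\varphi$ is the first mode of $H_T\delta(0)$ if the stage is free, and $\alpha=0$ if it is steered. By \eqref{eq:id}, at time $T$,
\[\delta=G'\big(r-\la r,h\ra\varphi\big)+(G'/G-1)(z-\varphi).\]
Put $\|r\|_*=\|r\|_1+L^2|\la r,h\ra|$. By Lemma~\ref{lem:mismatch} and Proposition~\ref{prop:base},
\begin{equation}\label{eq:out}
\E_T\|\delta(T)\|_1\leqslant Ce^{\omega_1T}\E_T\|r\|_*+\Lambda\ve L^{1+2\eta},
\end{equation}
where $C$ depends only on $\vr$.

We estimate $r$ through \eqref{eq:duh}. By \eqref{eq:w}, the sites $x\geqslant b$ contribute at most $\Lambda\ve L^{2\eta}$ to $\E_T\|r\|_*$. The boundary integral over $[2L^2,T]$ contributes at most $\Lambda\ve L^{1+2\eta}$, by \eqref{eq:w}, the bound $\int_0^\infty\|H_s(b-1,\cdot)\|_1\dd s\leqslant b$ and the second point of Lemma~\ref{lem:heat}. For $s\leqslant2L^2$, the kernel $k(s)=H_{T-s}(b-1,\cdot)$ satisfies
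\begin{equation}\label{eq:k}
\|k(s)\|_*+L^2\|\partial_sk(s)\|_*\lesssim1/L .
\end{equation}

\emph{Free stage.} By \eqref{eq:k} and Lemma~\ref{lem:mom}, the boundary integral over $[0,2L^2]$ contributes at most $\Lambda\ve L^{1+2\eta}$. Moreover $\|H_T\delta(0)-\alpha\varphi\|_*\leqslant Ce^{-\omega_2T}\|\delta(0)\|_1$. So the right-hand side of \eqref{eq:out} is at most $(Ce^{-3\pi^2T_0/2}+o(1))\ve L^2$, with $C$ depending only on $\vr$. This is less than $\ve L^2/2$ for large $T_0$.

\emph{Steered stage.} The function $v$ satisfies \eqref{eq:duh} without error, $v(T)=0$, and $v_b=0$ after time $L^2$. After subtracting it, what remains to be estimated is $\frac12\int_0^{2L^2}k(s)\dd\Phi(s)$, where
\[\Phi(t)=\int_0^t(\td_b-v_b)\dd s .\]
By \eqref{eq:k} and an integration by parts, its norm $\|\cdot\|_*$ is at most
\begin{equation}\label{eq:parts}
\frac CL\Big(|\Phi(2L^2)|+L^{-2}\int_0^{2L^2}|\Phi(t)|\dd t\Big).
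\end{equation}
The drift of $\td$ is $D\td+\dot U(\ind_{b_0}-\vr^{1-b_0}\ind_1)$, and the term at site $1$ is negligible. Testing against $g$ gives
\[\Phi(t)=\la\td(0)-\td(t),g\ra+\frac b{b_1}\int_0^t\td_{b_1}\dd s+\Big(g_{b_0}U(t)-\int_0^tv_b\dd s\Big)+\mathcal N(t),\]
with $\mathcal N$ a martingale. We bound the four terms in mean.

The first one is at most $\Lambda(\|\td(0)\|_1+\|\td(t)\|_1)$. By \eqref{eq:H} and \eqref{eq:w}, this is at most $\Lambda\ve L^{2+2\eta}$, both at time $2L^2$ and on average over $[0,2L^2]$. The second one is $O(\ve L^3\log\log L/\log L)$ by \eqref{eq:w2}. The third one is $O(\ve L^3/\log L)$ by \eqref{eq:U}.

For the last one, a jump made by both systems enters $\td$ with the factor $1/G'-1/G=O(\ve L^{2\eta})$. The rates of the other jumps were bounded in the proof of Lemma~\ref{lem:mom}. Up to a negligible term, the bracket of $\mathcal N$ thus grows before $\tau$ at a rate at most
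\[C\sum_{x\leqslant b_1}\beta_x(b_1-x+1)^2\big(|\delta_x|+\ve L^{2\eta}z_x+|\dot U|\ind_{x=b_0}\big).\]
Since $\beta_x$ decreases geometrically below $b_1$, \eqref{eq:w2} and \eqref{eq:U} give
\[\E\,\mathcal N(T\wedge\tau)^2\lesssim\beta_{b_1}(b_2-b_1)\frac{\ve L^3}{\log L}\lesssim(\ve L^3)^2\frac{\log\log L}{\log L}.\]
Inserting these bounds in \eqref{eq:parts} and \eqref{eq:out}, we get $\E_T\|\delta(T)\|_1\lesssim\ve L^2(\log\log L/\log L)^{1/2}$. For large $N$ this is less than $\ve L^2(\log L)^{-1/4}$.
\end{proof}

\begin{prop}\label{prop:close}
The cost of the steering tends to $0$, and $\P(\tau\leqslant s_{k_*})\to0$. In particular $\|\delta(s_{k_*})\|_1\leqslant L^{-j_1-1/2}$ with probability tending to one.
\end{prop}
\begin{proof}
By (a) and \eqref{eq:U}, in a steered stage,
\[\int u^2a'n'_{b_0}\dd t\lesssim\frac{\ve L^{1+\eta}}{\beta_{b_0}}\int|\dd U|\lesssim\ve L^{1+3\eta}\leqslant L^{-\eta}.\]
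There are $O(\log L)$ stages, so the total cost tends to $0$. By Lemma~\ref{lem:gir}, path events whose probability tends to one for the true system also have this property for $n'$.

This applies to $\{\tau^b=L^2\log L\}$. It also applies to the event that $\int_Jz'_{b_0}\dd t\geqslant c|J|$ for all steered stages and all $J$, by Lemma~\ref{lem:occ}, since $\beta_{b_0}\leqslant L^{2-\eta}$. On these events (d) does not occur, because $a'/G'\gtrsim1$ while $|Q_J|\lesssim\ve L^{1+\eta}|J|/\log L$.

In a given stage, (a) and (b) have probability $O(L^{-\eta})$, by Markov's inequality, \eqref{eq:H} and Lemma~\ref{lem:mom}. Consider (c). At the beginning of the stage $\|\delta\|_1<\beta_{b_2}$, so the two systems agree on $[b_2,\infty)$. They then come to differ there at a rate at most
\[p|n'_{b_2-1}-n_{b_2-1}|+|a'-a|\sum_{x\geqslant b_2}n_x\lesssim\big(|\delta_{b_2-1}|+\ve L^{2\eta-2}\|z\|_1\big)/\beta_{b_2}.\]
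By \eqref{eq:w2} and Proposition~\ref{prop:base}, (c) has probability $O(\log^{-2}L)$. Summing over the stages concludes.
\end{proof}

\subsection{Exact coalescence}\label{sec:exact}

The two systems now agree at all the sites that hold few particles, but they may still differ by as many as $N/L^{C}$ particles in the bulk. One more null control, applied where particles are plentiful, removes this difference.

\begin{prop}\label{prop:exact}
For every $K$ there is $j_1$ such that the following holds. Let $m=\lfloor L-j_1\log_\vr L\rfloor$ and $s\in[t_N,L^2\log L-2L^2)$. The coupling can be continued from time $s$, with true rates for $n$ and at a cost tending to $0$ for $n'$, in such a way that
\[\P\big(\|\delta(s)\|_1<\beta_m,\ n(s+2L^2)\neq n'(s+2L^2)\big)\to0 .\]
\end{prop}
\begin{proof}
Put the origin of time at $s$, write $\ve=\beta_m\asymp L^{-j_1}$, and assume that $\|\delta(0)\|_1<\ve$. Then $n'_x=n_x$ for $x\geqslant m$. By Proposition~\ref{prop:base}, applied to $n$ with $m+2$ in the role of $b$, with probability tending to one we have on $[0,2L^2]$
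\begin{equation}\label{eq:star}
\|z\|_1\leqslant L^{C_2},\qquad z_x\gtrsim1\ \text{ for }x\leqslant m+1,\qquad G\asymp1 .
\end{equation}
We return to the true rates as soon as this fails. In this proof the exponents denoted by $C$ do not depend on $j_1$, and $j_1$ is taken large compared with them. Set $\|v\|^2=\sum_{x<m}v_x^2/\beta_x$.

\emph{Step 1: a target.} Take $v$ from Lemma~\ref{lem:null} with $R=m$ and $v^0=\delta(0)$, and replace it by $0$ on $[m,\infty)$. Then $\partial_tv=Dv+\rho$, where $\rho=O(\ve)$ is supported on $\{m-1,m\}$. Define
\[z^*=(z+Gv)/\zeta,\qquad\zeta=1+G\la v,h\ra=1+O(\ve).\]
Then $z^*(0)=z'(0)$, $z^*(L^2)=z(L^2)$, $\la z^*,h\ra=1$ and $|z^*_x-z_x|\leqslant L^C\ve$. From \eqref{eq:alg} and \eqref{eq:sde},
\begin{equation}\label{eq:target}
\dd z^*=\Big(Dz^*+\big(\tfrac12z^*_1-\lambda_*\big)z^*+\frac G\zeta\big(\rho-\la\rho,h\ra z^*\big)\Big)\dd t+\frac{\dd M}\zeta .
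\end{equation}

\emph{Step 2: following the target on $[0,L^2]$.} Let $\xi=(z'-z^*)\ind_{x<m}$, and let $\Gamma$ be a power of $L$, chosen below independently of $j_1$. We modify the rates of $n'$ in two ways.
\begin{itemize}
\item Each channel that changes a site $x\geqslant m$ is given the rate it has in $n$. The systems then keep agreeing on $[m,\infty)$.
\item For $2\leqslant x<m$, the rate of rebirth into $x$ is $a'n'_x-\Gamma\xi_x/\beta_x$.
\end{itemize}
We give up if $\|\xi\|>1$. Until then $|\xi_x|\leqslant\sqrt\ve$ and $|\delta_x|\leqslant L^C\ve+|\xi_x|$. By \eqref{eq:star}, all the rates are therefore changed by a factor in $[1/2,2]$.

We have $\la\xi,h\ra=(1/\zeta-1)\sum_{x\geqslant m}n_x/N=O(L^C/N)$. Hence the second modification adds $-\Gamma\xi$ to the drift of $z'$ at every site $x<m$, including $x=1$, up to $O(\Gamma L^C/N)$ at that site. Subtracting \eqref{eq:target}, the drift of $\xi$ on $\{1,\dots,m-1\}$ is
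\[D\xi+(a'-\lambda_*)\xi+\tfrac12\xi_1z^*-\Gamma\xi+F .\]
Here $F$ consists of a term $O(L^C\ve+|\xi_{m-1}|)$ at site $m-1$, and of multiples of $\ind_1$ and of $z^*$ with coefficients $O(N^{-2/3})$. Since $\|z^*\|^2\leqslant L^C/\beta_1$, we get
\[\|F\|^2\lesssim\|\xi\|^2+L^C\ve,\qquad\|\xi_1z^*\|\leqslant L^C\|\xi\|,\qquad\|D\xi\|\lesssim\|\xi\| .\]

A step from $x$, or a rebirth into $x$, changes $\xi$ by a vector of squared norm $O(\beta_x)$ if one system makes it alone, and $O(\ve^2\beta_x)$ if both make it. The squared norms of the jumps thus accumulate at a rate at most
\[L^C\ve^2+C\sum_{x<m}\big(|\delta_x|+|\delta_1|z_x+\Gamma|\xi_x|\big)\leqslant L^C\big(\ve+\Gamma\sqrt\ve\,\|\xi\|\big),\]
where we used $\|\xi\|_1\lesssim\sqrt\ve\,\|\xi\|$. Altogether, the drift of $\|\xi\|^2$ is at most $(L^C-2\Gamma)\|\xi\|^2+L^C\Gamma^2\ve$, with $C$ independent of $\Gamma$. Take $\Gamma=L^C$. As $\xi(0)=0$, optional stopping gives, with a larger $C$,
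\begin{equation}\label{eq:energy}
\E\|\xi(\hat\tau)\|^2+\E\int_0^{\hat\tau}\|\xi\|^2\dd t\leqslant L^C\ve,
\end{equation}
where $\hat\tau$ is the minimum of $L^2$ and of the time at which we give up. So, with probability tending to one, we do not give up, and $\|\delta(L^2)\|=\|\xi(L^2)\|\leqslant\ve^{1/4}$.

By \eqref{eq:star}, the cost per unit time is $O(\Gamma^2\|\xi\|^2)$ for the second modification. For the first one it is at most
\[C\delta_{m-1}^2/\ve+C\delta_1^2\sum_{x\geqslant m}n_x\leqslant L^C(\ve+\|\xi\|^2).\]
By \eqref{eq:energy}, the total cost is at most $L^C\ve$, which tends to $0$.

\emph{Step 3: removing the last differences.} From time $L^2$ on, give every channel of $n'$ the rate it has in $n$, with one exception: for $2\leqslant x<m$, the rate of rebirth into $x$ is $an_x-(n'_x-n_x)$. For each $x\geqslant2$, the integer $|n'_x-n_x|$ is then a pure death process with individual rate $1$. Since both systems have $N$ particles, they are equal after a further time $2\log N\leqslant L^2$, except with probability at most $2/N$.

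Meanwhile $\sum_{x\geqslant2}\delta_x^2/\beta_x$ does not increase. It dominates a constant times $\delta_1^2/\beta_1$, by $\la\delta,h\ra=0$ and the Cauchy--Schwarz inequality. So $\|\delta\|^2\lesssim\sqrt\ve$ throughout, and the rates are again changed by a factor in $[1/2,2]$. By \eqref{eq:star}, the cost per unit time is at most
\[C\sum_{x<m}\frac{(n'_x-n_x)^2}{n_x}+CN(a'-a)^2\lesssim\|\delta\|^2\lesssim\sqrt\ve .\]
The cost of this step is $O(L^2\sqrt\ve)$, which tends to $0$.
\end{proof}

\subsection{Conclusion}\label{sec:concl}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statements about $\pi_N$ are contained in Proposition~\ref{prop:inv}. The distance to $\pi_N$ is nonincreasing in time, so we may assume that $\eta$ is small.

\emph{Upper bound.} Let $K'\geqslant K$, and let $n,n'\in\mathcal C_{K'}$. Run the coupling of Section~\ref{sec:coupling}, with a parameter $\eta'$, until $s_{k_*}$. Then run that of Proposition~\ref{prop:exact}. By Propositions~\ref{prop:close} and~\ref{prop:exact}, the two systems are equal at time $t=s_{k_*}+2L^2$ with probability tending to one, and the total cost tends to $0$. By Lemma~\ref{lem:gir},
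\[\sup_{n,n'\in\mathcal C_{K'}}\|P_t(n,\cdot)-P_t(n',\cdot)\|_{TV}\to0 .\]
By \eqref{eq:time}, and since $T_0$ depends only on $\vr$, we have $t\leqslant(1+\eta)t_N$ when $\eta'$ is small enough. Integrating over $n'$ with respect to $\pi_N$ gives
\[\limsup_N\Delta_N((1+\eta)t_N)\leqslant\limsup_N\pi_N(\mathcal C_{K'}^c).\]
Let $K'\to\infty$.

\emph{Lower bound.} Apply Proposition~\ref{prop:base} for the class $\mathcal C_{K'}$, and let $A=\{\|z-\varphi\|_1>L^{1+\eta/2}\}$. The last point of that proposition at time $t_N$, and the invariance of $\pi_N$, give $\pi_N(A)\leqslant\pi_N(\mathcal C_{K'}^c)+o(1)$.

Now start all the particles at $1$, and let $t=(1-\eta)t_N$. In the proof of Proposition~\ref{prop:base} we then have $\sigma=0$ and $S\asymp1$. Test \eqref{eq:duh} against $\psi_x=\frac b\pi\sin(2\pi x/b)\ind_{x<b}$. On $\{t<\tau^b\}$, the bound on $I$ gives
\[\la z(t),\psi\ra/G_t=\vr\psi_1e^{-\omega_2t}+O(e^{-\omega_1t}\Lambda/L).\]
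Here $\psi_1\to2$ and $e^{-(\omega_2-\omega_1)t}\sim L^{-1+\eta}$. Also $G_t\asymp L^3e^{\omega_1t}$ by \eqref{eq:G}. Hence $\la z(t),\psi\ra\gtrsim L^{2+\eta}$. Since $\la\varphi,\psi\ra=0$ and $|\psi_x|\leqslant L$, it follows that $\|z(t)-\varphi\|_1\gtrsim L^{1+\eta}$. So $A$ has probability tending to one at time $t$. Letting $N\to\infty$ and then $K'\to\infty$ concludes.
\end{proof}

Theorem~\ref{thm:main} also holds when a killed particle chooses among the $N-1$ others. This multiplies the rebirth rates by $N/(N-1)$, which costs $O(1/N)$ per unit time. By Lemma~\ref{lem:gir}, the path laws of the two chains up to time $L^3$ are then within $N^{-1/3}$ in total variation, uniformly in the initial configuration. Moreover $e^{-qt/(N-1)}V_t/G_t$ is a supermartingale for the modified chain. The drift inequality in the proof of Proposition~\ref{prop:inv} therefore changes only by $o(1)$, and both bounds carry over.

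\end{document}
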